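\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\alg}[1]{\boldsymbol{#1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\SSS}{\mathcal S}
\newcommand{\XX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\jj}{\mathbf j}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[An integral Harish-Chandra homomorphism]{An Integral Harish-Chandra Homomorphism for Nonlinear Covers of $p$-adic Groups}
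\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Harish-Chandra homomorphism over $\ZZ[1/p]$ for every finite central extension, tame or wild, of a reductive $p$-adic group: an explicit ring of Weyl group invariants maps to the center of each integral Hecke algebra, and the Hecke algebra is a finite module over it. As a consequence, second adjointness holds for all such covers, over every ring in which $p$ is invertible. The proofs are local and use no Langlands parameters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Much of the complex representation theory of reductive $p$-adic groups rests on two theorems of Bernstein. Hecke algebras are finite modules over their centers, and parabolic induction is left adjoint to the opposite Jacquet functor. Both theorems carry over to nonlinear covers \cite{BD,FP,KS}. To study congruences one needs them over $\ZZ[1/p]$. There Bernstein's arguments fail, because supercuspidal representations no longer split off as direct summands.

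For linear groups, Dat \cite{Dat2} proved integral second adjointness for minimal parabolic subgroups, and for groups with a suitable theory of types. The general linear case was settled by Dat, Helm, Kurinczuk and Moss \cite{DHKM}. Their central elements are the excursion operators of Fargues and Scholze \cite{FS}, for which we know no published substitute on covers. For covers of degree prime to $p$, Howard and Weissman \cite{HW} developed the depth zero theory of Moy and Prasad, and Le and Zhao \cite{LZ} have since constructed depth zero supercuspidal L-packets. That approach needs the cover to split over pro-$p$ subgroups, which can fail when $p$ divides the degree.

In this paper we treat an arbitrary finite central extension $\tilde G$, and prove a statement sharper than finiteness. Let $\alg S$ be a maximal split torus, with Weyl group $W$. A lattice $\Lambda$ of finite index in $X_*(\alg S)$ lifts to $\tilde G$. Let $N$ be a multiple of $|W|$. If $(L,\sigma)$ is a cuspidal pair, then the central character of $\sigma$, composed with projection onto the center of $L$, is a character of $N\Lambda$. Evaluation at these characters defines a ring homomorphism to the complex Bernstein center,
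$$\gamma\colon \ZZ[1/p][N\Lambda]^W\longrightarrow \fz(\tilde G).$$
Our main result (Theorem \ref{Main}) is the following. \emph{For every compact open subgroup $K$ there is an $N$ such that $\gamma$ induces a homomorphism to the center of $\ZZ[1/p][K\backslash\tilde G/K]$, and makes this Hecke algebra a finitely generated module.} At the Iwahori level of a linear group, $\gamma$ comes from Bernstein's familiar description of the center. At general level, its integrality appears to be new even for linear groups. We do not bound $N$, and we do not describe the whole center.

The new ingredient concerns the pro-$p$ Iwahori subgroup. Following \cite{Dat2} and \cite{CMO}, an irreducible representation $\tau$ of a Levi factor of this group has a canonical lift $I_P(\tau)$. We say that $\eta$ degenerates to $I_P(\tau)$ if $\tau$ occurs in its unipotent invariants, and we prove that a chain of degenerations never returns to its start (Theorem \ref{Acyclic}). A representation that cannot degenerate further serves as a minimal $K$-type: on it, the leading term of the intertwining integral is injective. It follows that the zeros and the leading coefficient of Harish-Chandra's $j$-function are units away from $p$ (Theorem \ref{Units}). Orbital integrals then supply enough central elements.

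Several ideas are borrowed. The use of valued coefficient fields is due to Dat \cite{Dat1}. The link between second adjointness and inversion of the intertwining operator comes from Bezrukavnikov and Kazhdan \cite{BK}. Moy and Tadi\'c \cite{MT} studied Fourier transforms of orbital integrals in relation to the Bernstein center. The embedding of a Hecke algebra in cuspidal families, and the passage from finiteness to second adjointness, follow Bernstein and \cite{DHKM}.

The result has three uses. It gives noetherianity and second adjointness for all covers, wild ones included; these are basic tools for modular questions such as the theta correspondence studied in \cite{Tri}. It attaches to each irreducible modular representation of a given level an analogue of the infinitesimal character, with finite fibres. Finally, for linear groups over $p$-adic fields it proves the theorems of \cite{DHKM} without the Fargues--Scholze construction.

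\section{Structure Theory}

Our notation for groups is as follows.
\begin{itemize}
\item $F$ is a finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field of order $q$. Boldface letters are $F$-groups, and ordinary letters their $F$-points.
\item $\alg G$ is connected reductive, $\alg S$ is a maximal split torus, and $W$ is its Weyl group. A $W$-invariant inner product identifies $\fa=X_*(\alg S)\otimes\RR$ with its dual.
\item Parabolic and Levi subgroups always contain $S$. We write $P=MU$, $\bar P=M\bar U$, and $\delta_P(m)=|\det(\mathrm{Ad}\,m\mid \mathrm{Lie}\,U)|$.
\item For a Levi subgroup $L$, let $W_L$ be its Weyl group, $\fa_L=\fa^{W_L}$, and $\pr_L\colon\fa\to\fa_L$ the orthogonal projection. Let $L^1$ be the subgroup generated by compact subgroups. We view $Y_L=L/L^1$ as a lattice in $\fa_L$, with $\lambda(\varpi^{-1})\mapsto\lambda$, and put $X(L)=\Hom(Y_L,\CC^\times)$.
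\item An \emph{$L$-root} is an indivisible root $\alpha$ of the split center of $L$. It determines a Levi subgroup $L_\alpha$ in which $L$ is maximal. Let $h_\alpha$ be the generator of $(L\cap L_\alpha^1)/L^1$ with $\langle\alpha,h_\alpha\rangle>0$.
\item $\tilde G$ is a topological central extension of $G$ by a finite abelian group $\mu$ of order $n$. A tilde denotes a preimage. Unipotent radicals lift uniquely, and we identify them with their lifts.
\end{itemize}
For coefficients, we use these conventions.
\begin{itemize}
\item $\OO\subset\CC$ is the ring of all algebraic integers with $p$ inverted.
\item A \emph{valued field} is a field $k$ with a homomorphism $\OO\to k$ and a real non-archimedean absolute value which is at most $1$ on $\OO$. Thus $|p|=1$.
\item Representations are smooth. The functors $i_P,r_P$ are normalized and $\Ind_P$ is not. We write $e_J$ for averaging over a compact group $J$.
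\item Haar measures give open pro-$p$ subgroups volumes in $p^{\ZZ}$. They are chosen $W$-invariantly, and so that $dg=\delta_P(m)^{-1}du\,dm\,d\bar u$ on $U\tilde M\bar U$.
\item For $K\subset\tilde G$ compact open, $H_R(K)=R[K\backslash\tilde G/K]$. If $K$ is pro-$p$ and $p\in R^\times$, this is the convolution algebra of $R$-valued functions.
\end{itemize}

\subsection{Splittings}
Let $x$ be a point of the apartment of $S$. For large $r$, the Moy--Prasad group $G_{x,r}$ lifts to a subgroup of $\tilde G$. Two splittings over an open subgroup agree near the identity. So for large $r$ the lift has an Iwahori decomposition for every $P$, and is stable under any given compact group of automorphisms preserving $G_{x,r}$.

For $\lambda\in X_*(\alg S)$, the $2n$-th power of a lift of $\lambda(\varpi^{-1})$ does not depend on the lift. Commutators of such lifts lie in $\mu$, so this defines a $W$-equivariant embedding of $\Lambda=2nX_*(\alg S)$ in $\tilde G$. The subgroup $\Lambda_L=\Lambda\cap\fa_L$ is central in $\tilde L$ and has finite index in $Y_L$. If $|W|$ divides $N$, then $\pr_L(N\Lambda)\subset\Lambda_L$.

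\subsection{Deligne's extension}\label{Deligne}
Suppose that $\alg G$ is simply connected, absolutely almost simple and isotropic. Let $\mu(F)$ be the group of roots of unity in $F$, and $n_F$ its order. For each finite extension $E/F$, Deligne \cite{Del} constructs a topological central extension $\hat G_E$ of $\alg G(E)$ by $H^2(E,\ZZ/n_F(2))\cong\mu(F)$, functorially in $E$. By \cite{PR} and \cite{Pra}, $\hat G_F$ is the universal topological central extension of $G$.

Let $E/F$ be unramified of prime degree $m\nmid n_F$. The map $\hat G_F\to\hat G_E$ is the $m$-th power on $\mu(F)$, and $\Gal(E/F)$ acts trivially on $\mu(F)$. Hence $\hat G_F$ is the group of Galois fixed points in $\hat G_E$.

\subsection{Complex representations}\label{Complex}
We use the geometric lemma, Jacquet's lemma, Casselman's criterion and second adjointness for \emph{complex} representations of covers, together with the facts below. See \cite{BD,FP,KS}, and \cite[\S2]{Li}, which extends \cite{Wal} to covers.

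A \emph{pair} $(L,\sigma)$ consists of a Levi subgroup and an irreducible complex supercuspidal representation of $\tilde L$. It is \emph{normalized} if $\Lambda_L$ acts trivially. Every pair is a twist $(L,\sigma\chi)$ of a normalized one, with $\chi\in X(L)$. The Bernstein center $\fz(\tilde G)$ is the ring of regular functions on the variety of conjugacy classes of pairs. We evaluate such functions on irreducible representations through the cuspidal support.

Let $\Omega_K$ be the union of the components on which $i_Q(\sigma)^K\neq0$, where $Q$ has Levi factor $L$. It contains finitely many normalized pairs, and these induced representations together are faithful for $H_\CC(K)$. The map $z\mapsto z*e_K$ identifies the ring $\fz_K$ of regular functions on $\Omega_K$ with a central subalgebra of $H_\CC(K)$. Each component supports only finitely many essentially square-integrable representations up to twist.

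For an irreducible representation $\tau$ of $\tilde L$, the standard intertwining operator $J_{\bar Q|Q}(\tau\chi)$ is rational in $\chi$. These operators are compatible with subquotients and induction in stages, and factor into operators of rank one. The two composites of $J_{\bar Q|Q}$ and $J_{Q|\bar Q}$ equal one scalar $j^G_L(\tau\chi)$. For a pair $(L,\sigma)$, put $j_\alpha=j^{L_\alpha}_L$; then $j_\alpha(\sigma\chi)$ is a rational function of $\chi(h_\alpha)$. The poles of the two rank one operators occur only where two exponents of the Jacquet module coincide. If $\sigma$ is normalized, this forces $\chi(h_\alpha)$ to be a root of unity.

For $P=MU$, there is a rational function $\jj_M$ on the Bernstein variety of $\tilde M$ such that
\begin{equation}\label{jprod}
\jj_M(L,\sigma)=p^{e}\prod_{\alpha\text{ in }U}j_\alpha(\sigma),\qquad j^G_{L'}(\tau)=\jj_M(\tau)\,j^M_{L'}(\tau)\quad(L'\subset M).
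\end{equation}
Here the product is over $L$-roots, and $e=e(L,M)$ is an integer. With our measures, the Plancherel formula reads
\begin{equation}\label{Planch}
f(1)=\sum_L\frac{|W_L|}{|W|}\int\frac{\Theta_\tau(f)}{j^G_L(\tau)}\,d\tau .
\end{equation}
The integral is over the discrete series of $\tilde L$, the measure $d\tau$ is the discrete part of the Plancherel measure of $\tilde L$, and $\Theta_\tau$ is the character of $i_Q\tau$.

\subsection{Integral structures}\label{Integral}
Let $(L,\sigma)$ be normalized. The cusp forms of a given level on $\tilde L/\Lambda_L$ are supported in a fixed compact set. They form a finite-dimensional semisimple Hecke module defined over $\QQ$. So $\sigma$ has a model over a number field, consisting of compactly supported functions. Let $\OO_1$ be the intersection of $\OO$ with that field, enlarged to contain $\sqrt q$. The $\OO_1$-valued functions in the model form a $\tilde L$-stable lattice, finitely generated at each level. Let $\sigma_\OO$ be its extension to $\OO$. As $\OO$ is a B\'ezout domain, $\sigma_\OO$ is free at each level.

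Put $B_L=\OO[Y_L]$, with monomials $[y]$. For a regular function $z$, let $z_\sigma\in\CC[Y_L]$ be the function $\chi\mapsto z(L,\sigma\chi)$. Let $K$ be pro-$p$, and for a subring $R\subset\CC$ containing $1/p$ put
$$Z_R(K)=\fz_K\cap H_R(K).$$
The space $\fz_K$ is stable under $\mathrm{Aut}(\CC)$, so it is defined over $\QQ$, and $Z_\OO(K)=Z_{\ZZ[1/p]}(K)\otimes\OO$ by flatness. The algebra $H_\OO(K)$ acts on the finite free $B_L$-module $V_\sigma=i_Q(\sigma_\OO\otimes B_L)^K$, and $z\in Z_\OO(K)$ acts by $z_\sigma$. Hence $z_\sigma\in B_L$ for normalized pairs in $\Omega_K$.

\begin{defn}
For $N$ divisible by $|W|$, put $\SSS_N=\ZZ[1/p][N\Lambda]^W$, and $\SSS=\SSS_{|W|}$. For $f\in\SSS$, let $\gamma(f)\in\fz(\tilde G)$ be the function whose value at a pair $(L,\sigma)$, with central character $\omega_\sigma$, is the value of $f$ at the character $\omega_\sigma\circ\pr_L$.
\end{defn}

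For normalized $\sigma$, we obtain $\gamma(f)_\sigma$ from $f$ by substituting $[\pr_L\lambda]$ for $[\lambda]$. So $B_L$ is finite over $\gamma(\SSS)\otimes\OO$.

\begin{prop}\label{Rational}
Let $K$ be pro-$p$. Then $\gamma(\SSS)$ maps into $Z_\QQ(K)$, and the ring $H_{\ZZ[1/p]}(K)\cdot\gamma(\SSS)$ is a finite $\SSS$-module.
\end{prop}
\begin{proof}
Conjugating a representation by an automorphism of $\CC$ conjugates its cuspidal support, up to an unramified quadratic twist coming from $\sqrt q$. This twist is trivial on $\Lambda_L$. So $\gamma(f)$ is fixed by $\mathrm{Aut}(\CC)$. The ring in question acts faithfully on the sum of the $\OO_1$-forms of the $V_\sigma$. This sum is a finite module over the noetherian ring $\SSS$, and so is its $\SSS$-linear endomorphism ring.
\end{proof}

\section{Degenerations of Iwahori types}\label{Degen}

In this section $\alg G$ is as in Section \ref{Deligne}, and $\tilde G=\hat G_F$. Fix a point $x$ inside an alcove of the apartment of $S$. For $E/F$ unramified, let $\Gamma^E$ be the unique Sylow pro-$p$ subgroup of the preimage of $\alg G(E)_{x,0+}$ in $\hat G_E$. Put $\Gamma=\Gamma^F$.

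We consider finitely many representations at a time, and we tacitly divide by a lift of a deep Moy--Prasad subgroup on which they are trivial. Thus $\Gamma^E$ becomes a finite $p$-group. The Moy--Prasad filtration, followed by the $p$-part of $\mu(F)$, gives a chain of normal subgroups
$$\Gamma^E=\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_s=1.$$
For every $P=MU$, each $\Gamma_j$ has an Iwahori decomposition $\Gamma_j=U_jM_j\bar U_j$; see \cite{KP}. Only parabolic subgroups defined over $F$ are used.

The jumps contributed by a root $\alpha$ of $S$ lie in $\alpha(x)$ plus a fixed countable set, and those contributed by the centralizer of $S$ lie in a fixed countable set. We choose $x$ generic, so that no two of these sets meet. Then, for each $j$ and each $P$,
\begin{equation}\label{Dich}
\text{either}\quad M_j=M_{j+1},\qquad\text{or}\quad U_j=U_{j+1}\text{ and }\bar U_j=\bar U_{j+1}.
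\end{equation}

\subsection{Fixed representations}
Call $\theta\in\Irr(\Gamma_j)$ \emph{$P$-fixed} if it has nonzero $U_j$-invariants and nonzero $\bar U_j$-invariants. The next proposition is known \cite{Dat2,CMO}.

\begin{prop}\label{Lift}
The map $\theta\mapsto\theta^{U_j}$ is a bijection from the $P$-fixed representations to $\Irr(M_j)$, and $\theta^{U_j}\cong\theta^{\bar U_j}$. Denote its inverse by $I_P$. On $\theta=I_P(\tau)$ we have
$$e_{U_j}e_{\bar U_j}e_{U_j}=\frac{\dim\tau}{\dim\theta}\,e_{U_j},$$
and the scalar is a power of $p$.
\end{prop}
\begin{proof}
The subgroups $M_jU_j$ and $M_j\bar U_j$ have product $\Gamma_j$ and intersection $M_j$. Mackey's formula gives
$$\Hom_{\Gamma_j}(\Ind_{M_jU_j}\tau,\ \Ind_{M_j\bar U_j}\tau')=\Hom_{M_j}(\tau,\tau'),$$
which proves the first sentence. Let $e_\tau$ be the central idempotent of $\tau$. The element $e_{U_j}e_\tau e_{\bar U_j}$ kills every irreducible representation except $\theta$. Its trace in the regular representation is $(\dim\tau)^2$. If $c$ is the scalar by which $e_{U_j}e_{\bar U_j}e_{U_j}$ acts on $\theta^{U_j}$, the same trace is $c\dim\tau\dim\theta$.
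\end{proof}

For $\eta\in\Irr(\Gamma_0)$, let $\XX_j(\eta)$ be the set of constituents of $\eta|_{\Gamma_j}$. It is a single $\Gamma_0$-orbit.

\begin{prop}\label{Orbit}
\begin{enumerate}
\item Let $\theta=I_P(\tau')\in\Irr(\Gamma_j)$ and $g\in\Gamma_0$. If $(g\theta)^{U_j}\ne0$, then it is an $M_0$-conjugate of $\tau'$.
\item Suppose that $\XX_j(\eta)$ has a $P$-fixed member, and that $\tau\in\Irr(M_0)$ occurs in $\eta^{U_0}$. Then $\XX_j(\eta)$ is the orbit of $I_P(\tau_j)$, for any constituent $\tau_j$ of $\tau|_{M_j}$.
\item If $\eta$ is $P$-fixed, then every $\XX_j(\eta)$ has a $P$-fixed member.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Write $g=um\bar u$. Conjugation by $u$ preserves $U_j$ and is trivial on $M_jU_j/U_j$. So $(g\theta)^{U_j}\cong(m\bar u\theta)^{U_j}$. In the same way $(m\bar u\theta)^{\bar U_j}\cong m\tau'$. Thus $m\bar u\theta$ is $P$-fixed, and its $U_j$-invariants are $m\tau'$.

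(2) Let $I_P(\tau')\in\XX_j(\eta)$. Some conjugate of it has $\tau_j$ in its $U_j$-invariants. By (1), $\tau_j=m\tau'$, so $I_P(\tau_j)=mI_P(\tau')$.

(3) We have $e_{U_0}e_{\bar U_0}\neq0$ on $\eta$. Hence $e_{U_j}e_{\bar U_j}\neq0$ on some member of $\XX_j(\eta)$.
\end{proof}

\subsection{Absence of cycles}
\begin{defn}
For $\eta,\eta'\in\Irr(\Gamma^E)$, write $\eta\to\eta'$ if $\eta'\not\cong\eta$ and $\eta'=I_P(\tau)$ for some $P$ and some $\tau$ occurring in $\eta^{U_0}$.
\end{defn}

We use two results of Glauberman \cite[Ch.~13]{Isa}. Let an abelian $p'$-group $A$ act on a finite $p$-group $\Delta$. First, an $A$-stable transitive $\Delta$-set has an $A$-fixed point. Second, there is a bijection $\theta\mapsto\hat\theta$ from $\Irr(\Delta^A)$ to the set of $A$-invariant members of $\Irr(\Delta)$. If $A$ has prime order $m$, then $\hat\theta|_{\Delta^A}\equiv\pm\theta$ modulo $m$ times a virtual character.

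\begin{prop}\label{LargeE}
If $[E:F]$ is large, the relation $\to$ on $\Irr(\Gamma^E)$ has no cycles.
\end{prop}
\begin{proof}
Let $T$ be the group of elements of finite order prime to $p$ in $\alg S(E)$. It normalizes all the groups $\Gamma_j,U_j,M_j,\bar U_j$. Let $T_M$ be its intersection with the $E$-points of the split center of $\alg M$. Commutators of $T_M$ with $M_j$ give a pairing of a $p'$-group and a $p$-group into $\mu(F)$, so they are trivial. For large $E$, every root in $U$ is nontrivial on $T_M$. Hence $\Gamma_j^{T_M}=M_j$.

The $P$-fixed representations of $\Gamma_j$ are $T_M$-invariant, and there are $|\Irr(M_j)|$ of them. By Glauberman's bijection they are all the $T_M$-invariant ones. By the fixed point statement,
\begin{equation}\label{Stable}
\XX_j(\eta)\text{ is $T_M$-stable}\iff\XX_j(\eta)\text{ has a $P$-fixed member.}
\end{equation}

Let $\St_j(\eta)$ be the stabilizer of $\XX_j(\eta)$ in $T$. Note that $\St_j(\eta)\subset\St_{j+1}(\eta)$. Suppose $\eta\to\eta'=I_P(\tau)$, and let $i$ be the largest index with $\XX_i(\eta)\neq\XX_i(\eta')$. We claim that $\St_i(\eta)\subsetneq\St_i(\eta')$. The claim shows that the sequence $(|\St_s|,\dots,|\St_0|)$ increases lexicographically along each arrow, which proves the proposition.

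By Proposition \ref{Orbit}, $\XX_j(\eta')$ is the orbit of $I_P(\tau_j)$ for every $j$, and $\XX_i(\eta)$ has no $P$-fixed member. So by \eqref{Stable}, $T_M$ lies in $\St_i(\eta')$ but not in $\St_i(\eta)$.

The set $\XX_{i+1}(\eta)=\XX_{i+1}(\eta')$ does have a $P$-fixed member. In the second case of \eqref{Dich}, any member of $\XX_i(\eta)$ above it would be $P$-fixed. Therefore $M_i=M_{i+1}$, and we may take $\tau_i=\tau_{i+1}$.

Let $t\in\St_{i+1}(\eta')$. Then $I_P(t\tau_{i+1})$ is conjugate to $I_P(\tau_{i+1})$. By Proposition \ref{Orbit}(1), $t\tau_{i+1}$ is $M_0$-conjugate to $\tau_{i+1}$. Since $\tau_i=\tau_{i+1}$, the element $t$ stabilizes $\XX_i(\eta')$. Thus
$$\St_i(\eta)\subset\St_{i+1}(\eta)=\St_{i+1}(\eta')=\St_i(\eta'),$$
and the claim follows.
\end{proof}

\begin{thm}\label{Acyclic}
The relation $\to$ on $\Irr(\Gamma)$ has no cycles. Every nonempty subset of $\Irr(\Gamma)$ has a member with no arrow to another member.
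\end{thm}
\begin{proof}
Suppose there is a cycle. Let $E/F$ be unramified of a large prime degree $m$, exceeding $p$, $n_F$ and the dimensions of the representations in the cycle. Then $\Gamma$ is the fixed group of $\Gal(E/F)$ in $\Gamma^E$. By coprimality, the same holds for our finite quotients and their Iwahori factors. So we have correspondents $\hat\eta$ and $\hat\tau$.

Let $\Delta=M_0U_0\subset\Gamma^E$, with fixed group $\Delta'$. In the sum defining $\langle\hat\eta,\hat\tau\rangle_\Delta$, the summand is constant on Galois orbits, and the orbits outside $\Delta'$ have size $m$. Also $|\Delta|\equiv|\Delta'|\not\equiv0\pmod m$. Hence
$$\langle\hat\eta,\hat\tau\rangle_\Delta\equiv\pm\langle\eta,\tau\rangle_{\Delta'}\pmod m .$$
So if $\tau$ occurs in the $U$-invariants of a member $\eta$ of the cycle, then $\hat\tau$ occurs in those of $\hat\eta$. The same holds for $\bar U$. In particular $\eta'=I_P(\tau)$ implies $\hat\eta'=I_P(\hat\tau)$. The cycle therefore lifts to $\Gamma^E$, contradicting Proposition \ref{LargeE}.

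Arrows preserve triviality on a deep Moy--Prasad subgroup, so only finitely many representations can be reached from a given one. The second assertion follows.
\end{proof}

\section{Intertwining operators}

We return to a general cover $\tilde G$.

\subsection{Injectivity}
\begin{prop}\label{Inj}
Let $P=MU$ be a maximal parabolic subgroup and $k$ a complete valued field. Let $(\rho,V)$ be a smooth representation of $\tilde M$ on a normed $k$-vector space. Suppose that, for some $s>0$,
$$\|\rho(m)v\|=\delta_P(m)^s\|v\|\qquad(m\in\tilde M\cap\tilde G^1,\ v\in V).$$
For $f\in\Ind_P V$, the integral $Jf(g)=\int_{\bar U}f(\bar ug)\,d\bar u$ converges in the completion of $V$. If $f\neq0$, then $Jf\neq0$.
\end{prop}
\begin{proof}
Let $\alg G_1$ be the simply connected cover of the almost simple factor of $\alg G$ not contained in $\alg M$. Its image acts transitively on $P\backslash G$, and it has the same groups $U$ and $\bar U$. Write $\alg G_1$ as a restriction of scalars and pull back to its universal extension. This reduces us to the setting of Section \ref{Degen}, with the norm condition holding on all of $\tilde M$. Write $U_\Gamma=U\cap\Gamma$, and so on.

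Let $\xi\in\fa_M$ be proportional to $\log\delta_P$, with the sign such that each element of $U$ fixes $y+t\xi$ for $y$ in the apartment and $t\gg0$. Let $\beta$ be the Busemann function of this ray on the building \cite[II.8]{BH}, scaled so that $\beta(muz)=\beta(z)-\log\delta_P(m)$. For $y$ in the apartment and $\bar u\in\bar U$,
\begin{equation}\label{Bus}
\beta(\bar uy)\geq\beta(y),\quad\text{with equality only if }\bar uy=y.
\end{equation}
Indeed, $\bar u$ fixes $y'=y-t\xi$ for large $t$, so $y$ and $\bar uy$ are equidistant from $y'$. Starting from $y'$, the function $\beta$ decreases at the maximal rate only along the ray through $y$. It is also standard that $\beta(\bar uy)\to\infty$ as $\bar u\to\infty$ \cite[II]{Wal}.

The function $g\mapsto\|f(g)\|e^{s\beta(gx)}$ is left $\tilde P$-invariant and locally constant. Let $\|f\|$ be its maximum; this norm is $\Gamma$-invariant. Volumes have absolute value at most $1$, so $Jf$ converges.

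Suppose that the subrepresentation $\pi=\ker J$ is nonzero. Since $k$ is an $\OO$-algebra, the representation theory of $\Gamma$ over $k$ is the same as over $\CC$. By Theorem \ref{Acyclic}, choose an irreducible $\Gamma$-subspace $\eta\subset\pi$ with no arrow to any constituent of $\pi|_\Gamma$. Take $0\neq f\in\eta$. We have $\tilde G=\bigcup\tilde Pw\Gamma$, where $w$ runs through representatives of $W$. After translating $f$ by $\Gamma$, we may assume that $\|f\|$ is attained at some $w$. Put $P'=w^{-1}Pw=M'U'$.

Evaluation at $w$ is $U'$-invariant and $\tilde M'$-equivariant. So $e_{U'_\Gamma}f$ has the same value at $w$ as $f$, and the same norm. Replace $f$ by $e_{U'_\Gamma}f$. Some $\tau\in\Irr(M'_\Gamma)$ then occurs in $\eta^{U'_\Gamma}$, with a $\tau$-isotypic vector $f_1$ such that $f_1(w)\neq0$.

Translate $f_1$ by a suitable element of $\Lambda_{M'}$. We obtain a $\tau$-isotypic vector $f_2\in\pi$, fixed by $\bar U'_\Gamma$, with $f_2(w)\neq0$. Then $e_{U'_\Gamma}f_2\ne0$, so $I_{P'}(\tau)$ occurs in $\pi$. By the choice of $\eta$, we have $\eta\cong I_{P'}(\tau)$. Proposition \ref{Lift} now gives
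$$(e_{\bar U'_\Gamma}f)(w)=(e_{U'_\Gamma}e_{\bar U'_\Gamma}e_{U'_\Gamma}f)(w)=cf(w),\qquad c\in p^{\ZZ}.$$

The stabilizer of $y=wx$ in $\bar U$ is $w\bar U'_\Gamma w^{-1}$. Its contribution to $Jf(w)$ is thus a power of $p$ times $f(w)$, and has norm $\|f(w)\|$. For all other $\bar u$, \eqref{Bus} gives
$$\|f(\bar uw)\|\leq\|f\|e^{-s\beta(\bar uy)}<\|f\|e^{-s\beta(y)}=\|f(w)\|.$$
The inequality is uniform, since $\beta(\bar uy)$ is locally constant and tends to infinity. Hence $Jf(w)\neq0$, a contradiction.
\end{proof}

\subsection{Plancherel measures}
\begin{thm}\label{Units}
Let $(L,\sigma)$ be normalized and $\alpha$ an $L$-root. Put $X=\chi(h_\alpha)$. Then
$$j_\alpha(\sigma\chi)=uX^e\,\frac{\prod_i(X-c_i)}{\prod_i(X-\zeta_i)},$$
where $e\in\ZZ$, the numbers $u$ and $c_i$ are units in $\OO$, and the $\zeta_i$ are roots of unity.
\end{thm}
\begin{proof}
We may assume $G=L_\alpha$. Let $Q$ be the parabolic subgroup with Levi factor $L$ and root $\alpha$. Put $J=J_{\bar Q|Q}$ and $J'=J_{Q|\bar Q}$. Realize the induced representations on a special maximal compact subgroup, with values in $\sigma_\OO$. The defining integrals expand $J$ as a Laurent series in $X^{-1}$, and $J'$ as a Laurent series in $X$, both with coefficients preserving these lattices. For some $d$, multiplication by $(1-X^d)^d$ turns both into Laurent polynomials. Hence
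$$\Phi(X)=(1-X^d)^{2d}j_\alpha\in\OO[X^{\pm1}].$$

Let $k$ be a complete valued field and $X_0\in k$ with $|X_0|>1$. Enlarging $k$, choose $\chi\colon Y_L\to k^\times$ with $\chi(h_\alpha)=X_0$. Both operators specialize at $X_0$, and $J(X_0)$ is the convergent integral. It is injective by Proposition \ref{Inj}, applied with the norm defined by $\sigma_\OO$.

On the other hand $J'(X_0)\neq0$. To see this, take a section supported on $\bar Q$ times a small compact open subgroup of the radical of $Q$, and equal on that subgroup to a primitive vector $v$ of $\sigma_\OO$. Its image under $J'$ takes the value $p^av$ at $1$, for some integer $a$ independent of $X$. Since $JJ'=j_\alpha$, we conclude that $\Phi(X_0)\neq0$. Exchanging $Q$ and $\bar Q$ gives the same conclusion when $0<|X_0|<1$.

Write $\Phi=uX^e\prod(X-c_i)$ with $c_i\ne0$. Taking $\ell$-adic fields for $k$, with $\ell\neq p$, shows that each $c_i$ is a unit. If $u$ lay in a maximal ideal $\mathfrak m$ of $\OO$, then $\Phi$ would vanish identically over $k=(\OO/\mathfrak m)((t))$. So $u$ is a unit.
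\end{proof}

\begin{cor}\label{DS}
Let $(L,\sigma)$ be normalized. If $(L,\sigma\chi)$ is the cuspidal support of an essentially square-integrable representation $\pi$ of $\tilde G$, then $\chi(h_\alpha)\in\OO^\times$ for every $L$-root $\alpha$.
\end{cor}
\begin{proof}
If not, we can make $\CC$ a valued field in such a way that $\nu=\log|\chi|\in\fa_L$ is not orthogonal to all roots. Let $P=MU$ be the proper parabolic subgroup whose roots in $M$ are orthogonal to $\nu$ and whose roots in $U$ are positive on $\nu$. Then $\pi$ is a subquotient of $i_P\tau$ for an irreducible $\tau$ with support $(L,\sigma\chi)$. For $\alpha$ in $U$, the number $\chi(h_\alpha)$ is not a unit. By Theorem \ref{Units} the rank one operators are regular and bijective there, so $i_P\tau\cong i_{\bar P}\tau$.

The representation $\tau$ occurs once in $r_Pi_P\tau$. Indeed, by the geometric lemma the other constituents have supports $w(L,\sigma\chi)$ with $w\notin W_M$, and for these $w\nu\neq\nu$. By the two adjunctions, $\tau$ occurs in the Jacquet module of every nonzero subrepresentation of $i_P\tau$, and of every nonzero quotient of $i_{\bar P}\tau$. Hence $i_P\tau$ is irreducible and equals $\pi$. Now $\tau$ is a quotient of both $r_P\pi$ and $r_{\bar P}\pi$. Casselman's criterion places its real exponent in two opposite open cones, which is impossible.
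\end{proof}

\section{The integral center}

Fix a special maximal compact subgroup $K_0$ in good position, so that $G=PK_0$ for all $P$. We will prove the following property by induction on the semisimple rank.
\begin{itemize}
\item[(I)] For every pro-$p$ open $K$ and every normalized pair $(L,\sigma)$ in $\Omega_K$, the ring $B_L$ is integral over $\{z_\sigma: z\in Z_\OO(K)\}$.
\end{itemize}
If $K'\subset K$, then $Z_\OO(K')$ maps into $Z_\OO(K)$. So we may shrink $K$, and we assume that it is normal in $\tilde K_0$.

\subsection{Orbital integrals}
Let $P=MU$ be proper, and assume (I) for $\tilde M$. Put $K_M=K\cap\tilde M$. Every pair of $\tilde M$ lying over $\Omega_K$ lies in $\Omega_{K_M}$. For $L\subset M$, put $Y_L^0=(L\cap M^1)/L^1$.

Let $(L,\sigma)$ be a normalized pair in $\Omega_{K_M}$, and $\alpha$ an $L$-root in $U$. Form a list of numbers $c$ consisting of:
\begin{itemize}
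\item the poles $\zeta_i$ of $j_\alpha$, with multiplicity;
\item in addition, the values $\chi(h_\alpha)$ for which $(L,\sigma\chi)$ supports an essentially square-integrable representation of the cover of a Levi subgroup containing $L_\alpha$.
\end{itemize}
The list is finite, since twisting by an unramified character of that Levi subgroup does not change $\chi(h_\alpha)$. Its entries are units, by Corollary \ref{DS}.

For each triple $(\sigma,\alpha,c)$, choose $d\geq1$ and write $dh_\alpha=b+y$ with $b\in\Lambda_M$ and $y\in Y_L^0$. By (I), there is a monic polynomial $\Phi$ over $Z_\OO(K_M)$ such that $\Phi_\sigma(c^d[-y])=0$. Average its coefficients over the unitary characters in $X(M)$. This restricts them, as functions, to $\tilde M^1$, so they stay in $Z_\OO(K_M)$. It also preserves the equation. We may thus assume that $\Phi_{\sigma'}$ has coefficients in $\OO[Y_{L'}^0]$ for every normalized pair $(L',\sigma')$ in $\Omega_{K_M}$.

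The central element $b$ lies in $Z_\OO(K_M)$, and $\Phi(b)_\sigma$ is divisible by $[b]-c^d[-y]$, hence by $[h_\alpha]-c$. Taking the product over all triples, put
$$\varphi=\prod\Phi(b)\in Z_\OO(K_M),\qquad\psi=\varphi\,\jj_M.$$
By \eqref{jprod} and Theorem \ref{Units}, $\psi$ is regular on $\Omega_{K_M}$ and $\psi_\sigma\in B_L$. Moreover $\psi(L,\sigma\chi)=0$ for every $\chi$ as in the second item above. For $P=G$ we put $\varphi=\psi=1$. For $a\in\Lambda_M$, define a regular function on $\Omega_K$ by
\begin{equation}\label{za}
z_{P,a}(L,\sigma)=\sum_{w\in W_M\backslash W,\ wL\subset M}(a\psi)(wL,w\sigma).
\end{equation}

\begin{prop}\label{Orbital}
The function $z_{P,a}$ lies in $Z_\OO(K)$.
\end{prop}
\begin{proof}
For $f\in H_\OO(K)$, define
$$f^P(m)=\frac{\vol(K)}{\vol(\tilde P\cap K)}\,\delta_P(m)^{1/2}\sum_{k\in\tilde P\backslash\tilde G/K}\int_Uf(k^{-1}muk)\,du,$$
with representatives $k$ in $\tilde K_0$. Then $f^P\in H_\OO(K_M)$. Computing the diagonal blocks of $f$ on $(i_P\pi)^K$ shows that $\mathrm{tr}\,(i_P\pi)(f)=\mathrm{tr}\,\pi(f^P)$ for admissible $\pi$. The number $D(f)=(a\varphi*f^P)(1)$ lies in $\OO$.

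Apply \eqref{Planch} to $\tilde M$, use \eqref{jprod}, and average over $W$:
\begin{align*}
D(f)&=\sum_{L\subset M}\frac{|W_L|}{|W_M|}\int(a\psi)(\tau)\frac{\Theta_\tau(f)}{j^G_L(\tau)}\,d\tau\\
&=\sum_L\frac{|W_L|}{|W|}\int\Big(\sum_{w\in W_M\backslash W,\ wL\subset M}(a\psi)(w\tau)\Big)\frac{\Theta_\tau(f)}{j^G_L(\tau)}\,d\tau.
\end{align*}
Let $(L_0,\sigma)$ be the cuspidal support of $\tau$. The inner sum differs from $z_{P,a}(L_0,\sigma)$ by the terms with $wL_0\subset M$ and $wL\not\subset M$. For such $w$, some $wL_0$-root lies in both $wL$ and $U$. Since $w\tau$ is square-integrable, $\psi(wL_0,w\sigma)=0$. So the inner sum is $z_{P,a}(\tau)$, and \eqref{Planch} for $\tilde G$ gives $D(f)=(z_{P,a}*f)(1)$.

Take for $f$ the characteristic function of $Kg^{-1}K$, whose volume is a power of $p$. It follows that $(z_{P,a}*e_K)(g)\in\OO$.
\end{proof}

\subsection{Integrality}
Let $(L,\sigma)$ be a normalized pair in $\Omega_K$. Let $k$ be a field over $\OO$, and $\chi\colon Y_L\to k^\times$ a character. For $z\in Z_\OO(K)$, write $z(\chi)$ for the image of $z_\sigma$ under $\chi\colon B_L\to k$.

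Let $v\colon k^\times\to\RR$ be a homomorphism. We call it \emph{adapted} to $\chi$ if no element of $\chi(Y_L)$ with $v>0$ is integral over the ring generated by $\OO$ and $\chi(Y_L)\cap\ker v$. There are two examples:
\begin{itemize}
\item $k$ is a valued field and $v=\log|\cdot|$;
\item $k$ has positive characteristic and $\chi(Y_L)\cap\ker v$ is torsion.
\end{itemize}

\begin{prop}\label{Detect}
Assume (I) for proper Levi subgroups. Let $v$ be adapted to $\chi$, and put $\nu=v\circ\chi\in\fa_L$. Let $P=MU$ have the roots orthogonal to $\nu$ in $M$, and the roots positive on $\nu$ in $U$. Then $a\mapsto z_{P,a}(\chi)$ is a linear combination of characters of $\Lambda_M$, in which $\chi|_{\Lambda_M}$ has nonzero coefficient.
\end{prop}
\begin{proof}
By \eqref{za}, this function is $\sum_w\psi(w\chi)\,(w\chi)(a)$. If $w\chi$ and $\chi$ agree on $\Lambda_M$, then $\pr_M(w\nu)=\nu$. Comparing lengths gives $w\nu=\nu$, so $w\in W_M$. The coefficient is therefore $\psi(\chi)$.

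Each $b$ used in defining $\varphi$ has $\langle\nu,b\rangle>0$, while $\nu$ vanishes on $Y_L^0$. Since $\Phi$ is monic and $v$ is adapted, $\Phi(b)(\chi)\neq0$. Thus $\varphi(\chi)\neq0$. Likewise, for $\alpha$ in $U$, the element $\chi(h_\alpha)$ is not in the image of $\OO$. By Theorem \ref{Units}, the numerator and denominator of $\jj_M$ are nonzero at $\chi$. So $\psi(\chi)\neq0$.
\end{proof}

\begin{prop}\label{PropI}
Property (I) holds for every cover $\tilde G$.
\end{prop}
\begin{proof}
Assume it for proper Levi subgroups, and let $A\subset B_L$ be the image of $Z_\OO(K)$. If $B_L$ is not integral over $A$, some valuation of the fraction field of $B_L$ is bounded by $1$ on $A$ and nontrivial on $Y_L$. Let $\Delta_1$ be the convex subgroup of its value group generated by the values on $Y_L$. As $Y_L$ is finitely generated, $\Delta_1$ has a largest proper convex subgroup $\Delta_2$, and $\Delta_1/\Delta_2$ embeds in $\RR$.

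Coarsen the valuation by dividing by $\Delta_1$. The resulting valuation ring contains $B_L$. Its residue field $k$ carries a valuation with group $\Delta_1/\Delta_2$. We obtain a valued field $k$ and a map $\chi\colon B_L\to k$, bounded on $A$, with $\nu=\log|\chi|\neq0$.

By Proposition \ref{Orbital}, $a\mapsto z_{P,a}(\chi)$ is bounded. By Proposition \ref{Detect} and the independence of characters, $\chi|_{\Lambda_M}$ is a linear combination of translates of this function. So it too is bounded. As $\nu\in\fa_M$, this gives $\nu=0$, a contradiction.
\end{proof}

\begin{prop}\label{Separate}
Let $k$ be a field over $\OO$ of positive characteristic. Let $(L,\sigma)$ and $(L',\sigma')$ be normalized pairs in $\Omega_K$, and let $\chi,\chi'$ be $k$-valued characters of $Y_L,Y_{L'}$. Suppose $z(\chi)=z(\chi')$ for all $z\in Z_\OO(K)$. Then the characters $\chi\circ\pr_L$ and $\chi'\circ\pr_{L'}$ of $N\Lambda$ are $W$-conjugate for some $N$.
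\end{prop}
\begin{proof}
Choose $v$ injective modulo torsion on the group generated by the values of $\chi$ and $\chi'$. It is adapted to both, and defines $\nu$ and $\nu'$. Let $P$ be attached to $\nu$. We have $z_{P,a}(\chi)=z_{P,a}(\chi')$ for all $a$. By Proposition \ref{Detect} and the independence of characters, $\chi$ and some $w\chi'$ agree on $\Lambda_M$. Hence $\nu=\pr_M(w\nu')$, and $\|\nu\|\leq\|\nu'\|$. By symmetry the lengths are equal, so $\nu=w\nu'$. By the choice of $v$, the characters $\chi\circ\pr_L$ and $w(\chi'\circ\pr_{L'})$ differ by one of finite order.
\end{proof}

\subsection{The Harish-Chandra homomorphism}
\begin{thm}\label{Main}
Let $\tilde G$ be any finite central extension of $G$, and $K$ any compact open subgroup. There is a multiple $N$ of $|W|$ such that $\gamma$ induces a homomorphism from $\SSS_N=\ZZ[1/p][N\Lambda]^W$ to the center of $H_{\ZZ[1/p]}(K)$. For every commutative $\ZZ[1/p]$-algebra $R$, the algebra $H_R(K)$ is a finite module over $R[N\Lambda]^W$.
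\end{thm}
\begin{proof}
Suppose first that $K$ is pro-$p$ and normal in $\tilde K_0$. Put $Z=Z_{\ZZ[1/p]}(K)$ and $C=Z\cdot\gamma(\SSS)\subset Z\otimes\QQ$. By Proposition \ref{Rational}, $C$ is finite over $\SSS$, so it is a finitely generated ring. The ring $C\otimes\OO$ embeds in $B=\prod B_L$, the product being over normalized pairs in $\Omega_K$. By Proposition \ref{PropI}, $B$ is integral over $Z$. So $C$ is finite over $Z$, and $C/Z$ is killed by an integer $D$ prime to $p$.

Fix a prime $\ell\mid D$. Consider two homomorphisms from $C$ to an algebraically closed field $k$ of characteristic $\ell$, which agree on $Z$. Choose one map $\OO\to k$, and extend both to $\OO$-algebra maps $B\to k$, by integrality. Proposition \ref{Separate} shows that they agree on $\gamma(\SSS_N)$ for some $N$. Apply this at the finitely many generic points of $\mathrm{Spec}(C\otimes_ZC\otimes\mathbb F_\ell)$. We obtain one integer $N_\ell$ that works for all such pairs of homomorphisms.

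Localize at $\ell$, and put $C'=Z\cdot\gamma(\SSS_{N_\ell})$. The inclusion $Z\subset C'$ is finite, is an isomorphism after inverting $\ell$, and is injective on points with values in a field. So it induces a universal homeomorphism of spectra. By \cite[Tag 0CNF]{St}, every element of $C'$ then has an $\ell^i$-th power in $Z$, for some $i$. Apply this to finitely many generators. There is an $e$ with $x^{\ell^e}\in Z+\ell C'$ for all $x\in C'$, since this condition defines a subring. Choose $m$ with $\ell^mC'\subset Z$. Then $x^{\ell^{e+m}}\in Z$ for all $x\in C'$.

For $\lambda\in N_\ell\Lambda$, let $s_\lambda$ be the sum of the monomials in the $W$-orbit of $\lambda$. The addition law for Witt vectors gives symmetric integral polynomials $w_i$ in these monomials with
$$s_{\ell^r\lambda}=\sum_{i=0}^r\ell^iw_i^{\ell^{r-i}}.$$
Each $w_i$ lies in $\SSS_{N_\ell}$. Take $r=e+2m$ and apply $\gamma$. The terms with $i\geq m$ lie in $\ell^mC'\subset Z$. Those with $i<m$ lie in $Z$ because $r-i\geq e+m$. Orbit sums span the invariants, so $\gamma(\SSS_{\ell^rN_\ell})$ lies in the localization of $Z$ at $\ell$.

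Let $N$ be a common multiple of $|W|$ and of the numbers $\ell^rN_\ell$, for $\ell\mid D$. Then $\gamma(\SSS_N)\subset Z$. Since $\SSS$ is finite over the noetherian ring $\SSS_N$, Proposition \ref{Rational} shows that $H_{\ZZ[1/p]}(K)$ is finite over $\SSS_N$.

For general $K$, choose $K'\subset K$ of the above kind. As a space of functions, $H_{\ZZ[1/p]}(K)$ consists of the $K$-bi-invariant elements of $H_{\ZZ[1/p]}(K')$. So it is stable under $\gamma(\SSS_N)$ and finite over it. Finally, tensor with $R$.
\end{proof}

\begin{cor}\label{Finite}
\begin{enumerate}
\item If $R$ is a noetherian $\ZZ[1/p]$-algebra, then $H_R(K)$ is noetherian and finite over its center, and the center is a finitely generated $R$-algebra.
\item Let $K$ be pro-$p$, and $k$ algebraically closed of characteristic different from $p$. The irreducible $k$-representations with nonzero $K$-invariants map to $\Hom(N\Lambda,k^\times)/W$, with finite fibres.
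\item An irreducible $\overline{\QQ}_\ell$-representation, $\ell\ne p$, has an admissible stable lattice if and only if, for its cuspidal support $(L,\sigma)$, the group $\Lambda_L$ acts on $\sigma$ by units.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (1) and (2) hold for any algebra finite over $R[N\Lambda]^W$. For (3), identify $\overline\QQ_\ell$ with $\CC$. If there is a lattice, then $\gamma(\SSS_N)$ acts by integral scalars. Since $\ZZ[1/p][N\Lambda]$ is integral over $\SSS_N$, the character $\omega_\sigma$ takes unit values on $\Lambda_L$. Conversely, if it does, then $\sigma$ is a unit-valued twist of a normalized representation. Induce the lattice of Section \ref{Integral} and pass to a subquotient.
\end{proof}

\subsection{Second adjointness}
\begin{thm}\label{Adj}
For every commutative $\ZZ[1/p]$-algebra $R$ and every $P=MU$, the functor $\Ind_{\bar P}$ on smooth $R\tilde M$-modules is left adjoint to $V\mapsto\delta_P^{-1}\otimes V_U$.
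\end{thm}
\begin{proof}
Let $K=K_UK_MK_{\bar U}$ be a lift of a deep Moy--Prasad subgroup, and $N$ as in Theorem \ref{Main}. Choose $a\in N\Lambda\cap\fa_M$ strictly contracting $U$, and put $t=e_Kae_K$. Consider the polynomial
$$\Phi(X)=\prod_{w\in W}\big(X-\delta_P(a)^{1/2}[wa]\big)\in\SSS_N[X].$$
By Jacquet's lemma and the geometric lemma, every nonzero eigenvalue of $t$ on $i_Q(\sigma\chi)^K$ is a root of the specialization of $\gamma(\Phi)$. These spaces have bounded dimension and together are faithful. So $t^r\gamma(\Phi)(t)^r=0$ for some $r$. The constant term of $\Phi$ is a unit of $\SSS_N$. Hence
$$t^r=t^{r+1}h,\quad\text{with }h\in H_{\ZZ[1/p]}(K)\text{ commuting with }t.$$
It follows that, for every smooth $R\tilde G$-module $V$, the module $V^K$ is the direct sum of $\ker t^r$ and a submodule on which $t$ is bijective.

The rest is Bernstein's argument. Put $K_m=a^mKa^{-m}$ for $m\in\ZZ$. Translation identifies each averaging map $V^{K_{m+1}}\to V^{K_m}$ with $t$. The colimit as $m\to-\infty$ is $(V_U)^{K_M}$. Let $Y=R[\tilde M/K_M]$. Then $\Ind_{\bar P}Y$ is the compact induction of $R$ from $K_M\bar U$, which is the colimit of the modules $R[\tilde G/K_m]$ as $m\to+\infty$. So
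$$\Hom(\Ind_{\bar P}Y,V)=\varprojlim V^{K_m},\qquad\Hom(Y,\delta_P^{-1}\otimes V_U)=\varinjlim V^{K_m}.$$

For any $Y$, the open cell embeds $Y$ in $\delta_P^{-1}\otimes(\Ind_{\bar P}Y)_U$, and so gives a natural map from the first Hom group to the second. For our $Y$ it is, up to a unit, the map from the limit to the colimit through $V^K$. This is bijective by the decomposition above. The modules $R[\tilde M/K_M]$ generate the category, and both sides carry colimits in $Y$ to limits. So the map is bijective for all $Y$.
\end{proof}

\section{Covers of the Symplectic Group}

Let $\alg G=\alg{Sp}_{2r}$, and let $\tilde G$ be any quotient cover of $\hat G_F$, of degree $n$. The case $n=2$ is the metaplectic group. Wild cases include every nontrivial cover over $\QQ_2(\sqrt{-1})$, and the $p$-fold cover over $\QQ_p(\zeta_p)$.

Here $X_*(\alg S)=\bigoplus\ZZ e_i$, and $W$ is the group of signed permutations. Put $X_i=[2nNe_i]$. Then $\SSS_N$ is the polynomial ring on the elementary symmetric functions $t_1,\dots,t_r$ of the elements $X_i+X_i^{-1}$. Suppose that $(L,\sigma)$ is a pair with
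$$L=GL_{r_1}\times\dots\times GL_{r_k}\times Sp_{2r_0}.$$
To evaluate $\gamma(t_j)$ on it, set $X_i=1$ for the $r_0$ indices in the symplectic block. For each index in a general linear block, set $X_i=\omega_\sigma(\pr_L(2nNe_i))$, a value which depends only on the block. Theorems \ref{Main} and \ref{Adj} take the following form.

\begin{thm}
Let $K\subset\tilde G$ be compact and open, and let $R$ be a commutative ring in which $p$ is invertible. For suitable $N$, the elements $\gamma(t_1),\dots,\gamma(t_r)$ define central elements of $H_R(K)$, and $H_R(K)$ is a finite module over $R[t_1,\dots,t_r]$. For every character $\epsilon\colon\mu\to R^\times$, second adjointness holds for $\epsilon$-genuine representations.
\end{thm}

The last assertion follows because induction and the Jacquet functor preserve the action of $\mu$. No condition relates $n$ to $p$ or to the characteristic of $R$.

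\end{document}
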